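# The Edrei–Thoma theorem for block Toeplitz matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the totally nonnegative doubly infinite block Toeplitz matrices, for blocks of any size and shape. For square symbols with nonzero determinant we prove a product formula in which Edrei's factor $e^{\gamma z}$ becomes an ordered exponential of affine Chevalley generators. This identifies the factor left undetermined by Lam and Pylyavskyy. For arbitrary blocks we show that the totally nonnegative matrices are exactly the limits of products of elementary ones. In particular, we characterize the Laurent series whose generalized Hurwitz matrix is totally nonnegative. The proof does not use the scalar Edrei–Thoma theorem.

## 1. Introduction

Infinite matrices are indexed by $\mathbb Z\times\mathbb Z$. A matrix is *totally nonnegative* (TN) if all its minors are nonnegative. It is *$(p,q)$-periodic*, or block Toeplitz with $p\times q$ blocks, if $a_{i+p,j+q}=a_{ij}$. We write "$n$-periodic" for $(n,n)$-periodic. Let $\mathcal T_{p,q}$ be the set of $(p,q)$-periodic TN matrices. The *symbol* of $A$ is
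$$\hat A(z)=\Big(\sum_k a_{i,j+qk}z^k\Big)_{1\le i\le p,\ 1\le j\le q}.$$

Let $S$ have ones in the positions $(i,i+1)$ and zeros elsewhere. We identify sequences with diagonal matrices. For an $n$-periodic sequence $t\ge0$ put $|t|=t_1+\dots+t_n$ and $\pi(t)=t_1\cdots t_n$. Following [LP1], define the *whirl* and the *curl*
$$W(t)=I+tS,\qquad C(t)=(I-tS)^{-1}=\sum_{m\ge0}(tS)^m.$$

### Known results

* The case $p=q=1$ is classical [AESW, E, T]. The upper unitriangular TN Toeplitz matrices have symbols $e^{\gamma z}\prod(1+\beta_kz)/\prod(1-\alpha_kz)$, with nonnegative summable parameters.
* The case $(p,q)=(2,1)$ is that of Hurwitz-type matrices. It was settled by Holtz–Tyaglov [HT] and Dyachenko [D1, D2, D3].
* The case $(r,1)$ is that of generalized Hurwitz matrices, studied for polynomials in [GS, HKK]. For series with $r\ge3$, Dyachenko [D3] gave a necessary condition and left sufficient conditions open.
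* For polynomial symbols of any shape, Angarone [An] proved that the TN matrices are the weight matrices of cylindrical networks, extending [LP1].
* For square symbols, Dahmen, Micchelli and Smith [DMS] characterized the determinant and deduced a factorization of the symbol. De Boor, Jia and Pinkus [BJP] proved an $LDU$ factorization for boundedly invertible TN matrices.
* Lam and Pylyavskyy [LP1, LP2] factored every unitriangular periodic TN matrix into curls, whirls, limits of products of Chevalley generators, and a remaining *regular* factor. They left the regular factor undetermined. Lam [L] singles out the classification of power series symbols as much harder than the polynomial case.

For $n=1$, identifying the remaining factor as $e^{\gamma z}$ is the hard part of the Edrei–Thoma theorem.

### New results

Let $\sigma\ge0$. Let $h(x)=(h_i(x))_{i\in\mathbb Z}$ be a nonnegative $n$-periodic sequence depending measurably on $x\in[0,\sigma]$, with $|h(x)|=1$. Define an upper unitriangular matrix $T(h)$ by
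$$T(h)_{i,i+m}=\int_{0<x_1<\dots<x_m<\sigma}h_i(x_1)h_{i+1}(x_2)\cdots h_{i+m-1}(x_m)\,dx.$$
Equivalently, $T(h)=\Psi(\sigma)$, where $\Psi'=\Psi\,h(x)S$ and $\Psi(0)=I$. For $n=1$ its symbol is $e^{\sigma z}$. For $n=2$ its symbol is the transfer matrix of a Kreĭn string.

**Theorem A.**

1. *An $n$-periodic upper unitriangular matrix $X$ is TN if and only if*
$$X=\big(C(a^1)C(a^2)\cdots\big)\;T(h)\;\big(\cdots W(b^2)W(b^1)\big),\qquad \sum_k(|a^k|+|b^k|)<\infty.$$
*If $\hat X$ is entire, the curls can be omitted. If $\hat X^{-1}$ is also entire, then $X=T(h)$.*
2. *Let $A$ be $n$-periodic, with $\hat A$ convergent in some annulus and $\det\hat A\not\equiv0$. Then $A$ is TN if and only if $A=X_1^{\mathsf T}DX_2S^d$, where $X_1,X_2$ are as in part 1, $D$ is a positive $n$-periodic diagonal matrix, and $d\in\mathbb Z$.*

Call a matrix *elementary* if it is a nonnegative periodic upper or lower bidiagonal matrix, a curl, or a transposed curl. A *selector* is a periodic $0$–$1$ matrix whose ones form the graph of a strictly increasing partial map $\mathbb Z\to\mathbb Z$.

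**Theorem B.** *A $(p,q)$-periodic matrix $A$ is TN if and only if it is an entrywise limit of convergent products*
$$F_1\cdots F_k\,\Delta\,G_1\cdots G_l.\tag{1}$$
*Here the $F_i$ and $G_j$ are elementary, of periods $p$ and $q$ respectively, and $\Delta$ is a $(p,q)$-periodic selector. If $\hat A$ converges on $\mathbb C\setminus\{0\}$, bidiagonal factors suffice, and the symbols converge locally uniformly there.*

For power series, Theorem B describes all the fully interlacing matrices of Athanasiadis and Wagner [AW].

**Corollary C.** *Let $f=\sum f_kx^k$ converge in some annulus. The generalized Hurwitz matrix $H_r(f)=(f_{rj-i})$ is TN if and only if*
$$f(x)=g(x)\prod_k(1-\alpha_kx^r)^{-1}(1-\alpha_k'x^{-r})^{-1},$$
*with the factors expanded as geometric series, where:*

* *$\alpha_k,\alpha_k'\ge0$ are summable;*
* *$g$ is a locally uniform limit on $\mathbb C\setminus\{0\}$ of Laurent polynomials, each obtained from a monomial $x^d$ by finitely many substitutions $g_k\mapsto a_kg_k+b_kg_{k-1}$ with $r$-periodic $a,b\ge0$.*

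The new content is the identification of the middle factor $T(h)$, together with Theorem B and Corollary C. The removal of curls and whirls and the $LDU$ step are known, and we include short proofs in the form we need. We do not claim that $h$ is unique: for $n\ge3$ the braid relations show that it need not be.

The main step is Proposition 5. We push many small curls through a TN matrix and study the product that emerges on the other side. Either its limit is a left factor of the matrix, or the matrix obeys strong growth restrictions.

## 2. Preliminaries

### Finite matrices

A finite matrix is TP if all its minors are positive. Put $J=\operatorname{diag}((-1)^i)$. We use the following classical facts about finite matrices [P, FJ].

* **(F1)** TP matrices are dense among TN matrices. A matrix is TP if all its minors on consecutive rows are positive.
* **(F2)** If $G$ is TN and invertible, then $JG^{-1}J$ is TN.
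* **(F3)** An upper unitriangular TN matrix is a product of matrices $I+aE_{i,i+1}$ with $a\ge0$. The $LDU$ factors of an invertible TN matrix exist and are TN.
* **(F4)** The principal minors of a TN matrix satisfy $G[K\cup L]\,G[K\cap L]\le G[K]\,G[L]$.

**Lemma 1.** *All matrices in this lemma are finite.*

(a) *Let $[G\,|\,V]$ be TN, where $V$ has $N$ columns and any $N$ consecutive rows of $V$ are independent. Form the rows $G'_i=G_i+\sum_{s=1}^Nc_{is}G_{i+s}$, with coefficients chosen so that the same combination of rows of $V$ vanishes. Then $G'$ is TN.*

(b) *Let $G$ be TN with rows $0,\dots,N$. For a set $K$ of $N$ columns, let $d_s(K)$ be the minor on $K$ omitting row $s$. If $K\le K'$ elementwise, then $d_s(K')d_N(K)\ge d_s(K)d_N(K')$.*

(c) *Let $G$ be TN, $l<i<\min R$, $|K|=|R|+1$ and $k\ge\min K$. Then*
$$g_{lk}\det G_{\{i\}\cup R,K}\le g_{ik}\det G_{\{l\}\cup R,K}.$$

*Proof.* By (F1) we may assume that the matrices are TP.

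(a) For $N=1$, scale the rows so that $V$ consists of ones. The minor of $G'$ on rows $i,\dots,i+m-1$ and columns $K$ equals the minor of $[G_{\cdot,K}\,|\,V]$ on rows $i,\dots,i+m$. So $G'$ is TP. For general $N$, eliminate the columns of $V$ one at a time, starting from the right.

(b) It suffices to move one element of $K$ one step to the right. The Desnanot–Jacobi identity for the square matrix on the columns $K\cup K'$ then writes the difference of the two sides as a product of two minors.

(c) The ratio $g_{lk}/g_{ik}$ decreases in $k$, so we may take $k=\min K$. Let $R=\{r_1<r_2<\dots\}$; the case $R=\emptyset$ is trivial. Scale the rows so that column $k$ consists of ones. As in (a), the rows
$$G_i-G_l,\quad G_{r_1}-G_i,\quad G_{r_2}-G_{r_1},\ \dots$$
form a TP matrix on the columns $K\setminus\{k\}$. The left determinant is that of these rows with the first omitted. The right one is obtained from it by adding $G_i-G_l$ to the row $G_{r_1}-G_i$, so it is larger. ∎

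### Periodic matrices

Put $\|A\|=\sum_{i=1}^p\sum_j|a_{ij}|$, and call $A$ *summable* if this is finite. This norm is submultiplicative. Let $R(A)$ be the outer radius of convergence of $\hat A$.

The *rescaling* $a_{ij}\mapsto\rho^{j/q-i/p}a_{ij}$, with $\rho>0$, preserves products, total nonnegativity and the forms appearing in our theorems. If $\hat A$ converges in an annulus, some rescaling makes $A$ summable.

Let $m_k(A)$ be the sum of the entries of the coefficient of $z^k$ in $\hat A$. If $A$ is TN, so is the Toeplitz matrix $(m_{l-k})$, since it arises by summing adjacent rows and columns. Thus $(m_k)$ is log-concave and has no internal zeros. In particular, the symbol of a summable TN matrix converges near the unit circle.

**Lemma 2.**

(a) *If $A_\nu\in\mathcal T_{p,q}$ converge entrywise to a summable $A\ne0$, then $\|A_\nu-A\|\to0$.*

(b) *Every $A\in\mathcal T_{p,q}$ is an entrywise limit of matrices in $\mathcal T_{p,q}$ whose symbols converge in some annulus.*

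*Proof.* (a) There are $k,k'$ with $m_{k+1}(A)<m_k(A)$ and $m_{k'-1}(A)<m_{k'}(A)$. For large $\nu$, log-concavity then gives uniform geometric bounds on both tails of $(m_l(A_\nu))_l$.

(b) If $\hat A$ converges in no annulus, then $(m_k)$ is a positive geometric sequence. Rescale it to be constant. By Cauchy–Binet, every $2\times2$ minor of $A$ with rows in different blocks and columns in different blocks vanishes. So each bounded sequence $(a_{i,j+qk})_k$ has a Toeplitz matrix of rank at most one, and is therefore constant. It follows that all $2\times2$ minors vanish, so $a_{ij}=u_iv_j$ with periodic $u,v\ge0$.

For $0<\rho<1$ the matrix $(\rho^{|k-l|})=(1-\rho^2)C(\rho)^{\mathsf T}C(\rho)$ is TN. Hence so is $(u_iv_j\rho^{|\lceil j/q\rceil-\lceil i/p\rceil|})$. Let $\rho\uparrow1$. ∎

The next lemma is the pole removal of [AESW], in the matrix form of [LP1].

**Lemma 3.** *Let $A\in\mathcal T_{p,q}$ be summable, with no zero row and with $R(A)<\infty$. Then $A=C(t)A'$, where $\pi(t)=1/R(A)<1$ and $A'\in\mathcal T_{p,q}$ is summable.*

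*Proof.* Since no row is zero, the $2\times2$ minors show that the support of each column is an interval. Choose an entry of $\hat A$ with outer radius $R(A)$, say in column $j$. Then $a_{ij}>0$ for all $i\ll0$.

The ratios $a_{i,j+qk}/a_{i+1,j+qk}$ are therefore defined for large $k$, and they are nonincreasing in $k$. Their limits $t_i$ are $p$-periodic, and $\pi(t)=1/R(A)$ by the ratio test. Apply Lemma 1(a) with column $j+qk$ as $V$ and let $k\to\infty$. This shows that $A'=(I-tS)A$ is TN. ∎

### Unitriangular matrices

Let $\mathcal U_n$ be the set of upper unitriangular matrices in $\mathcal T_{n,n}$. For $X\in\mathcal U_n$ put
$$|X|=\sum_{i=1}^nx_{i,i+1},\qquad X^*=JX^{-1}J.$$
By (F2), $X^*\in\mathcal U_n$. Also $(XY)^*=Y^*X^*$, $W(t)^*=C(t)$, $|X^*|=|X|$ and $|XY|=|X|+|Y|$. Each factor of a product in $\mathcal U_n$ is entrywise at most the product. The $2\times2$ minors give
$$x_{ij}\le x_{i,i+1}\cdots x_{j-1,j}\le|X|^{j-i}\qquad(i<j).\tag{2}$$
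So each set $\{|X|\le c\}$ is compact for entrywise convergence, and the infinite products in Theorem A converge. On $\{|X|\le1/2\}$, entrywise convergence implies norm convergence of both $X$ and $X^{-1}$.

Let $\mathcal P_n$ be the set of all matrices $T(h)$. Let $e_i$ be the matrix with ones in the positions $(i+nk,\,i+nk+1)$ and zeros elsewhere. Then $\exp(ae_i)\in\mathcal P_n$ for $a\ge0$.

**Lemma 4.**

(a) *$\mathcal P_n$ is a closed subsemigroup of $\mathcal U_n$, invariant under $*$. Every $Y\in\mathcal P_n$ is a limit of products of whirls and satisfies $y_{i,i+m}\le|Y|^m/m!$.*

(b) *Let $Y_\nu$ be finite products of curls with $|Y_\nu|$ bounded. Suppose that the largest value of $\pi(t)$ among the factors of $Y_\nu$ tends to $0$. Then every limit point of $(Y_\nu)$ lies in $\mathcal P_n$.*

*Proof.* (a) Multiplication corresponds to concatenating the functions $h$, and $*$ to reversing the variable $x$. The bound holds because $|T(h)|=\sigma$ and $h_i\le1$.

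Extend each $h$ by zero. If $\sigma_\nu\to\sigma$ and $h^\nu\to h$ weak-$*$ in $L^\infty$, then the products $h^\nu_i(x_1)\cdots h^\nu_{i+m-1}(x_m)$ also converge weak-$*$. Hence $T(h^\nu)\to T(h)$. Thus $\mathcal P_n$ is closed by weak-$*$ compactness, and step functions give a dense subset. For constant $h$ we have $T(h)=\lim_NW(\sigma h/N)^N$, which is TN.

(b) Given $t$, choose $i$ with $t_i$ minimal, and put
$$F(t)=\exp(t_ie_i)\exp(t_{i+1}e_{i+1})\cdots\exp(t_{i+n-1}e_{i+n-1})\in\mathcal P_n.$$
The $(j,j+m)$ entry of $C(t)$ is $t_j\cdots t_{j+m-1}$. That of $F(t)$ is the same monomial times a number in $[0,1]$. This number is $1$ if $m\le1$ or if $t_i$ does not occur in the monomial. So the entries differ only for $m\ge2$, and by at most $\pi(t)^{1/n}|t|^{m-1}$.

Replace the factors $C(t)$ of $Y_\nu$ by $F(t)$, one at a time. By (2), a fixed entry of the product changes in total by $O(\max\pi(t)^{1/n})$. ∎

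## 3. The extraction argument

Call $A\in\mathcal T_{p,q}$ **rigid** if

* $A$ is summable, has no zero row, and $R(A)=\infty$;
* there is no $Y\in\mathcal P_p\setminus\{I\}$ for which $Y^{-1}A$ is TN.

An $n$-periodic nonnegative matrix has **zero type** if $m\,(\max_ia_{i,i+m})^{1/m}\to0$ as $m\to+\infty$.

**Proposition 5.** *Let $A\in\mathcal T_{p,q}$ be rigid, with $p\ge q$. Then:*

(i) *$p=q$;*

(ii) *$A$ has zero type;*

(iii) *if $A\in\mathcal U_p$ and all $a_{i,i+1}>0$, then $A^*$ does not have zero type;*

(iv) *$\det\hat A\not\equiv0$.*

The proof occupies the rest of this section.

### Step 1. Pushing curls through $A$

Fix $\zeta>1$. Put $u=(\zeta^j)_j$ and $E=\sum_{m\ge0}(S/\zeta)^m$. The vector $v=Au$ is positive and satisfies $v_{i+p}=\zeta^qv_i$. So $t_i=v_i/v_{i+1}$ is $p$-periodic, with $\pi(t)=\zeta^{-q}$. Define
$$A^{(1)}=(I-tS)AE.$$
The matrix $AE$ is TN, and $\zeta^j(AE)_{ij}\to v_i$ as $j\to\infty$. By Lemma 1(a), $A^{(1)}$ is TN. It is clearly summable.

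The matrix $B=(I-tS)A$ satisfies $Bu=0$, so
$$a^{(1)}_{ij}=\sum_{l\le j}b_{il}\zeta^{l-j}=-\sum_{l>j}b_{il}\zeta^{l-j}.$$
The last expression shows that $R(A^{(1)})=\infty$.

We can therefore iterate with the same $\zeta$, as long as no zero row appears. This gives
$$A^{(N)}=M_NAE^N,\qquad M_N=(I-t^{(N)}S)\cdots(I-t^{(1)}S).$$
Put $Y_N=M_N^{-1}=C(t^{(1)})\cdots C(t^{(N)})$, with $A^{(0)}=A$ and $Y_0=I$.

### Step 2. The product $Y_N$ stays small; proof of (i)

*For every $\delta\in(0,1/2]$ there is $\theta\in(0,1)$ such that, whenever $1\le N\le\theta\zeta$, the matrix $A^{(N)}$ is defined and has no zero row, and $|Y_N|<\delta$.*

Suppose not. Then there are pairs $(N,\zeta)$ with $N/\zeta\to0$, where $N$ is the first index at which the conclusion fails for that $\zeta$. Along this sequence $\zeta\to\infty$, and $E$ and $E^{N-1}$ tend to $I$ in norm.

By Lemma 4(b), after passing to a subsequence, $Y_{N-1}\to Y\in\mathcal P_p$. The matrix $Y^{-1}A=\lim A^{(N-1)}$ is TN, so $Y=I$ by rigidity. Hence $A^{(N-1)}E\to A$.

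Since $(I-t^{(N)}S)A^{(N-1)}E\ge0$ and $A$ has no zero row, the sequences $t^{(N)}$ are bounded. Any limit point $t$ has $C(t)\in\mathcal P_p$ by Lemma 4(b), and $(I-tS)A$ is TN. So $t=0$. Thus $|Y_N|\to0$ and $A^{(N)}\to A$, which contradicts the failure at $N$. This proves the claim.

From now on, once $\delta$ is chosen, we take $\zeta=N/\theta$ and let $N\to\infty$. The arithmetic–geometric mean inequality gives
$$Np\,\zeta^{-q/p}\le|Y_N|<\delta.$$
For $p>q$ the left side is unbounded. This proves (i). Writing $n=p=q$, we have
$$n\theta\le|Y_N|<\delta.\tag{3}$$

### Step 3. Two estimates

Let $Z=(j^m\zeta^j)_{j\in\mathbb Z,\ 0\le m<N}$ and $V=AZ$. Since
$$M_kA=A^{(k)}(I-S/\zeta)^k\qquad(0\le k\le N),$$
we have $M_NV=0$.

Let $\tau_i$ be the determinant of the rows $i,\dots,i+N-1$ of $V$. We claim that $\tau_i\ne0$. Otherwise $Vc$ vanishes on these rows for some $c\ne0$. The recurrence $M_NVc=0$ has order $N$ and nonzero extreme coefficients, so $Vc=0$. Now $Zc$ is $\zeta^j$ times a polynomial of some degree $k<N$. Then $M_kVc$ is a nonzero multiple of $A^{(k)}u>0$, a contradiction.

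By Cauchy–Binet,
$$\tau_i=\sum_{|K|=N}\det A_{[i,i+N-1],K}\,\det Z_K,\qquad \det Z_K=\prod_{j\in K}\zeta^j\prod_{\substack{j,j'\in K\\ j<j'}}(j'-j)>0.\tag{4}$$
Hence $\tau_i>0$ and $\tau_{i+n}=\zeta^{nN}\tau_i$. (For $A\in\mathcal U_1$, the normalized terms of (4) form a Schur measure [O].)

Let $\varepsilon_i(k)$ be the fraction of the sum (4) contributed by the sets $K$ with $\min K\le k$.

**First estimate.** *For $l<i$ and all $k$,*
$$a_{lk}\,\varepsilon_i(k)\le a_{ik}\,(Y_N)_{li}.\tag{5}$$

Column $i$ of $Y_N$ takes the values $(1,0,\dots,0)$ on $[i,i+N-1]$, and it is annihilated by the rows of $M_N$ with index less than $i$. So at all indices $l<i$ it agrees with the combination of columns of $V$ that takes these same values. By Cramer's rule and Cauchy–Binet,
$$\tau_i\,(Y_N)_{li}=\sum_K\det A_{\{l\}\cup[i+1,i+N-1],K}\,\det Z_K.$$
Keep the terms with $\min K\le k$ and apply Lemma 1(c). This proves (5).

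**Second estimate.** Let $Z^k$ be $Z$ with the rows $j\le k$ replaced by zeros, and put $V^k=AZ^k$. Fix $i$, and let $d_s(\cdot)$ denote the minor on the rows $[i,i+N]\setminus\{i+s\}$. *Then*
$$(1-\varepsilon_i(k))\,d_s(V)\le d_s(V^k)\le d_s(V)\qquad(0\le s\le N).\tag{6}$$

Cauchy–Binet gives the upper bound, and also shows that $d_s(V^k)\uparrow d_s(V)$ as $k\to-\infty$.

For the lower bound we may assume $\varepsilon_i(k)<1$. Replace the polynomials $j^m$ by $(j-k)^m$, which changes no maximal minor. In this basis $Z^k$ is TN, since its nonzero rows form a scaled Vandermonde matrix with positive nodes. Therefore
$$[\,A_{\cdot,\le k}\,|\,V^k\,]\ \text{ is TN.}\tag{7}$$
In the same basis, $V^{k-1}$ is obtained from $V^k$ by adding $\zeta^kA_{\cdot,k}$ to the first column. So the first column of $V^{k-1}$, followed by $V^k$, forms a TN matrix. Lemma 1(b) gives
$$\frac{d_s(V^k)}{d_N(V^k)}\ge\frac{d_s(V^{k-1})}{d_N(V^{k-1})}.$$
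Iterating, the left side is at least $d_s(V)/d_N(V)$. Since $d_N(V^k)=(1-\varepsilon_i(k))\,d_N(V)$, this proves (6).

### Step 4. Proof of (ii)

Suppose that $A$ does not have zero type. Then there are $c>0$ and a residue class of $k$ modulo $n$ such that $a_{k-m,k}\ge(c/m)^m$ for infinitely many $m>0$.

Choose $\delta<c/e$. By (3) and Lemma 4(b), along a subsequence $Y_N\to Y\in\mathcal P_n$, with $Y\ne I$ and $|Y|\le\delta$. For these $k$ and large such $m$, (5) and Lemma 4(a) give
$$\limsup_N\varepsilon_i(k)\le a_{ik}\Big(\frac mc\Big)^m\frac{\delta^{m+i-k}}{(m+i-k)!}.$$
The right side tends to $0$ as $m\to\infty$. Since $\varepsilon_i(k)$ is nondecreasing in $k$, we get $\varepsilon_i(k)\to0$ for all $i$ and $k$.

Fix $k$ and a finite interval of rows. For large $N$, let $M^k$ have entries $(-1)^sd_s(V^k)/d_0(V^k)$ in the positions $(i,i+s)$ of these rows, for $0\le s\le N$. It annihilates $V^k$. By (7) and Lemma 1(a), $M^kA$ is TN on these rows and the columns $\le k$.

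The entries of $M_N$ are given by the same formula with $V$ in place of $V^k$. By (6), corresponding entries of $M^k$ and $M_N$ differ by factors tending to $1$, uniformly in $s$. Also $M_N\to Y^{-1}$ in norm. Thus $M^kA\to Y^{-1}A$ entrywise on the chosen rows.

The rows and $k$ were arbitrary, so $Y^{-1}A$ is TN. This contradicts rigidity.

### Step 5. Proof of (iii)

Choose $\delta\le\frac12\min_ia_{i-1,i}$. Then (5), with $l=i-1$ and $k=i$, gives $\varepsilon_i(i)\le1/2$.

If $\min K>i$, then $K\ge K_0=[i+1,i+N]$ elementwise. Moreover $\det A_{K_0,K_0}=1$ and $\det A_{[i,i+N-1],K_0}=a^*_{i,i+N}$. So Lemma 1(b), with $s=0$, gives
$$\det A_{[i,i+N-1],K}\le a^*_{i,i+N}\,\det A_{[i+1,i+N],K}.$$
Summing over these $K$ with the weights $\det Z_K$ yields $\tau_i/2\le a^*_{i,i+N}\,\tau_{i+1}$. Multiply over $i=1,\dots,n$ and use $\tau_{n+1}=\zeta^{nN}\tau_1$. We obtain
$$\max_ia^*_{i,i+N}\ge\tfrac12\zeta^{-N}=\tfrac12(\theta/N)^N$$
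for every $N$. So $A^*$ does not have zero type.

### Step 6. Proof of (iv)

For an $n$-periodic matrix $B$ put
$$\tilde B(w)=\big(w^{j-i}\hat B_{ij}(w^n)\big)_{1\le i,j\le n}.$$
This map is multiplicative. We use Euclidean operator norms for these $n\times n$ matrices. By (ii), $\|\tilde A(w)\|\le e^{o(|w|)}$ as $w\to\infty$.

Suppose that $\det\hat A\equiv0$. Then there is a row vector $c(w)\not\equiv0$ with $c\tilde A=0$, whose entries are zero or signed minors of $\tilde A$. It is holomorphic on $|w|\ge1$ and satisfies $\|c(w)\|\le e^{o(|w|)}$.

Take $\delta=1/2$. Define $\Theta_k$ by $\widetilde{t^{(k)}S}=w\Theta_k$. It is a weighted cyclic shift with $\Theta_k^n=\zeta^{-n}I$, so
$$(I-w\Theta_k)^{-1}=\frac{\sum_{m=0}^{n-1}(w\Theta_k)^m}{1-(w/\zeta)^n}.\tag{8}$$
Put $c_0=c$ and $c_k=c_{k-1}(I-w\Theta_k)^{-1}$. Then $c_k\tilde A^{(k)}=0$.

We claim that each $c_k$ is holomorphic on $|w|\ge1$. Assume this for $c_{k-1}$. The poles of (8) are simple and lie at the points with $w^n=\zeta^n$. At such a point, the columns of the residue lie in $\ker(I-w\Theta_k)$. With $v=A^{(k-1)}u$, this kernel is spanned by
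$$(v_iw^{-i})_{i=1}^n=\tilde A^{(k-1)}(w)\,(\zeta^jw^{-j})_{j=1}^n.$$
This vector is annihilated by $c_{k-1}(w)$, so the pole cancels. The claim follows.

On the circle $|w|=\lambda\zeta$ with $\lambda\ge2$, the norm of (8) is at most $2n(\zeta|t^{(k)}|)^{n-1}/\lambda$, because $\zeta|t^{(k)}|\ge1$. By the arithmetic–geometric mean inequality,
$$\prod_{k\le N}\zeta|t^{(k)}|\le(\zeta|Y_N|/N)^N\le\theta^{-N}.$$
Fix $\lambda$ with $2n\theta^{1-n}/\lambda\le e^{-2}$. For large $N$ we then have $\|c_N\|\le e^{-N}$ on $|w|=\lambda N/\theta$.

On $|w|=1$, the vector $c_N=c\tilde Y_N$ is bounded independently of $N$, by (2). Hadamard's three circles theorem gives
$$\log\max_{|w|=3/2}\|c_N\|\le O(1)-\frac{N\log(3/2)}{\log(\lambda N/\theta)}\longrightarrow-\infty.$$
But $c=c_N\tilde M_N$, and $\tilde M_N$ is uniformly bounded on $|w|=3/2$, by (2) applied to $Y_N^*$. Hence $c\equiv0$, a contradiction. This completes the proof of Proposition 5. ∎

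## 4. Proof of Theorem A

Convergent products and limits of TN matrices are TN. So in all three results only necessity needs proof.

### Part 1

Let $X\in\mathcal U_n$, rescaled so that $|X|<1$. Apply Lemma 3 repeatedly to get $X=C(a^1)\cdots C(a^k)X_k$ with $X_k\in\mathcal U_n$. Stop if $\hat X_k$ is entire. We have $\sum|a^k|\le|X|$, so if the process does not stop, then $R(X_{k-1})=1/\pi(a^k)\to\infty$. In either case the remainder $X_\infty$ is entrywise at most every $X_k$, so its symbol is entire.

Apply the same procedure to $X_\infty^*$. This gives
$$X_\infty=T\,(\cdots W(b^2)W(b^1)),$$
where $T^*$ has an entire symbol. So does $T$, since $T\le X_\infty$. This is the reduction of [LP1]. No curls are removed if $\hat X$ is entire, and no whirls are removed if $\hat X^{-1}$ is entire as well. It remains to show that $T\in\mathcal P_n$.

The factorizations $T=PBQ$ with $P,Q\in\mathcal P_n$ and $B\in\mathcal U_n$ form a nonempty compact set. Choose one with $|B|$ minimal. The symbols of $B$ and $B^*$ are entire, since $B\le T$ and $B^*\le T^*$. By minimality and the $*$-invariance of $\mathcal P_n$, both $B$ and $B^*$ are rigid.

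Proposition 5(ii), applied to $B^*$, says that $B^*$ has zero type. Proposition 5(iii), applied to $B$, then forces $b_{i,i+1}=0$ for some $i$. By (2), $B$ is block diagonal with identical $n\times n$ blocks. By (F3), it is a finite product of matrices $\exp(ae_j)$. Hence $T=PBQ\in\mathcal P_n$.

### Part 2

This step is the periodic case of the $LDU$ theorem of [BJP]. Rescale so that $\hat A$ converges and is invertible on the unit circle. Then $A$ has a summable periodic inverse $B$. Put $\beta=\|B\|$.

For $\Lambda=[1,N]$, choose $K=\{k_1<\dots<k_N\}$ maximizing $\det A_{\Lambda,K}$. The maximum exists because the columns of $A_{\Lambda,\cdot}$ tend to zero. It is positive because $AB=I$. Put $G=A_{\Lambda,K}$.

By Cramer's rule, the entries of $G^{-1}A_{\Lambda,\cdot}$ have modulus at most $1$. So those of $G^{-1}=G^{-1}A_{\Lambda,\cdot}B_{\cdot,\Lambda}$ have modulus at most $\beta$. This has two consequences.

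* Each column sum of $G$ is at least $1/\beta$. So $K\subset[1-c,N+c]$ for an integer $c$ independent of $N$. The nondecreasing sequence $k_i-i\in[-c,c]$ is therefore equal to a constant $d$ on an interval of at least $N/(2c+1)$ indices.
* We have $G[\Lambda\setminus\{i\}]\le\beta G[\Lambda]$. By (F4), $G[L\setminus\{i\}]\le\beta G[L]$ whenever $i\in L\subset\Lambda$.

Some value of $d$ occurs for infinitely many $N$. Replace $A$ by $AS^{-d}$. By periodicity,
$$A[L\setminus\{i\}]\le\beta A[L]\quad\text{for all finite }L\subset\mathbb Z\text{ and }i\in L.$$
In particular, all principal minors of $A$ are positive.

The section of $A$ on $[r,\infty)$ has an $LDU$ factorization with TN factors. Its entries satisfy $d_i\ge1/\beta$ and
$$d_iu_{ij}=\frac{\det A_{[r,i],\,[r,i-1]\cup\{j\}}}{\det A_{[r,i-1],[r,i-1]}}\qquad(r\le i\le j).$$
This ratio equals $a_{ij}$ when $r=i$. By (F4), applied to the matrix in the numerator, it does not increase as $r$ decreases. The same holds for $l_{ji}d_i$.

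So the factors converge as $r\to-\infty$, and their limits are periodic and TN. Throughout, $L$ and $U$ are entrywise at most $\beta A$. Dominated convergence gives $A=LDU$. Apply part 1 to $L^{\mathsf T}$ and $U$. ∎

The bound $L,U\le\beta A$ also shows that the symbols of the triangular factors converge wherever $\hat A$ does.

## 5. Proof of Theorem B

By Lemma 2(b) and rescaling, we may assume that $A$ is summable and nonzero. Let $\mathcal N_p$ be the norm closure of the products of summable elementary matrices of period $p$. Let $\mathcal N_{p,q}$ be the norm closure of the products (1) with summable factors. Then $\mathcal N_p$ is a semigroup containing $\mathcal P_p$ and $S^{\pm1}$, and $\mathcal N_p\mathcal N_{p,q}\subset\mathcal N_{p,q}$.

**Inserting zero rows.** Let $\Delta_0$ be a selector that inserts one zero row in each period, and let $F$ be elementary of period $p-1$. Then
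$$\Delta_0F=P\Delta_0,\tag{9}$$
where $P$ is a product of elementary matrices of period $p$. These are summable if $F$ is, and bidiagonal if $F$ is.

Indeed, if $F$ is upper bidiagonal, first copy into each new row the row below it. Then apply the bidiagonal matrix with the weights of $F$ in the old rows and zeros in the new rows. If $F$ is a curl, insert the weight $1$ at each new index and afterwards erase the new rows. The lower triangular cases are symmetric. Thus $\Delta_0\mathcal N_{p-1,q}\subset\mathcal N_{p,q}$.

We prove that $A\in\mathcal N_{p,q}$ by induction on $p+q$. After transposing, assume $p\ge q$. If $p=q$ and $\det\hat A\not\equiv0$, the claim follows from Theorem A and Lemmas 4(a) and 2(a). This includes the base case $p=q=1$. In the remaining case $\operatorname{rank}\hat A<p$ on the unit circle, and so $p\ge2$.

**An extremal factorization.** Let $\mathcal F$ be the set of factorizations $A=PB$ such that

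* $P\in\mathcal N_p$ has all column sums equal to $1$;
* $B\in\mathcal T_{p,q}$ is summable, with $\operatorname{rank}\hat B<p$ on the unit circle.

It contains the factorization $A=IA$. On $\mathcal F$ we have $\|P\|=p$ and $\|B\|=\|A\|$. Put
$$\Phi(B)=\sum_{i=1}^p\|B_{i,\cdot}\|_{\ell^2}\le\|A\|.$$

We claim that $\Phi$ attains its maximum on $\mathcal F$. Take a maximizing sequence $(P_\nu,B_\nu)$. Since
$$m_k(A)\le\sum_lm_l(P_\nu)\,m_{k-l}(B_\nu),$$
both $\max_lm_l(P_\nu)$ and $\max_lm_l(B_\nu)$ are bounded below by some $c>0$. Moving a power of $S^p$ from one factor to the other, we may assume $m_0(B_\nu)\ge c$. Choose integers $k_\nu$ with $m_0(S^{pk_\nu}P_\nu)\ge c$.

Along a subsequence, $B_\nu$ and $S^{pk_\nu}P_\nu$ converge entrywise to nonzero summable matrices. By Lemma 2(a) they converge in norm. So their product $S^{pk_\nu}A$ converges in norm, which forces $k_\nu$ to be bounded. A further subsequence therefore converges to a maximizer $(P,B)\in\mathcal F$.

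**Reducing the period.** Suppose that $B$ has no zero row. If $R(B)<\infty$, apply Lemma 3. If $R(B)=\infty$, then $B$ is not rigid, by Proposition 5(i) and (iv). In both cases $B=YB'$, where $Y\in\mathcal N_p\cap\mathcal U_p$, $Y\ne I$, and $B'$ is summable and TN. Since $Y^{-1}$ is summable, $\operatorname{rank}\hat B'<p$ on the unit circle.

Let $D$ be the diagonal matrix of column sums of $Y$. Put $Q=YD^{-1}$ and $B''=DB'$. Then $(PQ,B'')\in\mathcal F$, and
$$\Phi(B)\le\sum_{i=1}^p\sum_kQ_{ik}\,\|B''_{k,\cdot}\|_{\ell^2}=\Phi(B'').$$
By maximality, equality holds in each triangle inequality used here. For some $i$, both $Q_{ii}$ and $Q_{i,i+1}$ are positive. So rows $i$ and $i+1$ of $B''$ are linearly dependent. Either one of them is zero, or $B''=(I+ae_i)B'''$ with $a>0$, where $B'''$ is $B''$ with the rows congruent to $i$ modulo $p$ replaced by zeros.

In every case, $A=P_1\Delta_0B_1$ with $P_1\in\mathcal N_p$ and $B_1\in\mathcal T_{p-1,q}$ summable. The induction hypothesis and (9) give $A\in\mathcal N_{p,q}$.

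**Symbols without poles.** Suppose that $\hat A$ converges on $\mathbb C\setminus\{0\}$. Repeat the argument, allowing only bidiagonal factors in the definitions of $\mathcal N_p$ and $\mathcal N_{p,q}$.

In the nonsingular case, $X_1$ and $X_2$ in Theorem A have entire symbols, so they need no curls. In the other case, each row of $B$, $B''$ and $B_1$ is bounded by a multiple of a row of $A$. So their symbols also converge on $\mathbb C\setminus\{0\}$, and Lemma 3 is never used. Locally uniform convergence follows by applying Lemma 2(a) after each rescaling. ∎

## 6. Proof of Corollary C

Let $A=H_r(f)\in\mathcal T_{r,1}$ be nonzero, and rescale it to be summable. It has no zero column. Right multiplication by $\varphi(S)$ corresponds to multiplying $f$ by $\varphi(x^r)$.

Apply Lemma 3 to the matrices $(a_{-j,-i})$ and $A^{\mathsf T}$. If the outer radius of $\hat A$ is $1/\alpha<\infty$, this splits off a right factor $(I-\alpha S)^{-1}$. If the inner radius is $\alpha'>0$, it splits off a right factor $(I-\alpha'S^{-1})^{-1}$. Repeat, alternating between the two sides.

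Regard $(m_k(A)/\|A\|)_k$ as a probability distribution; it has finite variance. Each step removes a geometric convolution factor of variance $\alpha/(1-\alpha)^2\ge\alpha$, or the same with $\alpha'$. So all the parameters together are summable. The remainders therefore converge to a TN matrix $H_r(g)$. It is entrywise at most each remainder, so $g$ converges on $\mathbb C\setminus\{0\}$.

Apply Theorem B to $H_r(g)$, with bidiagonal factors. By (9), all factors can be moved to the left of $\Delta$. A lower bidiagonal matrix is an upper one times $S^{-1}$, and the shifts can be absorbed into $\Delta$. A nonzero $(r,1)$-periodic selector equals $H_r(x^d)$ for some $d$. Finally, left multiplication by $a+bS$ acts on the coefficients by $g_k\mapsto a_{-k}g_k+b_{-k}g_{k-1}$. ∎
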